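\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
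\title[Waveguides with arbitrary cross-section]{On scattering for the defocusing NLS on waveguides with arbitrary cross-section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove large data global well-posedness and scattering for the equation $i\partial_tu+\Delta u-V(y)u=|u|^{4/d}u$ on $\R^d_x\times Y_y$, for all $d\ge1$. The cross-section $Y$ is any surface of bounded geometry, compact or not, with or without boundary, and $V$ is any bounded potential, possibly plus a confining one. Nothing is assumed about trapping or about the spectrum. The problem is both mass-critical and energy-critical, and in this generality no resonant system describes its large scales. We replace the resonant system by a class of differential inclusions, and prove the mass-critical spacetime bound for that class without using conservation of energy.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
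\tableofcontents

\section{Introduction}
\subsection{Statements of the main results}
Let $d\ge1$, $p=4/d$ and $q=p+2$. We consider the Cauchy problem
\begin{equation}\label{nls}
i\partial_tu+\Delta_xu+\Delta_Yu-V(y)u=|u|^pu,\qquad u(0)=u_0,
\end{equation}
on $X=\R^d_x\times Y_y$, with the Dirichlet condition if $Y$ has a boundary. Our assumptions are the following.
\begin{itemize}
\item[(Y)] $Y$ is a complete smooth Riemannian surface of bounded geometry. That is, for some $r_0>0$, every ball of radius $r_0$ lies in a chart onto the unit disc or half-disc in which the metric and its inverse are uniformly bounded in $C^2$.
\item[(V)] $V=V_1+V_2$ is real, with $V_1\in L^\infty(Y)$, $V_2\ge1$ and $|\nabla V_2|\le CV_2$.
\end{itemize}
Adding a constant to $V$ only changes a phase, so we assume $V\ge V_2$. Put $H=-\Delta_Y+V$ and $\cL=-\Delta_x+H$. The energy space is $\cE=D(\cL^{1/2})$, which is $H^1_0(X)$ when $V$ is bounded. The power $p$ is mass-critical for $\R^d$ and energy-critical for $X$.

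\begin{theorem}\label{main}
Assume {\rm(Y)} and {\rm(V)}. For every $u_0\in\cE$, \eqref{nls} has a global solution, unique in the class of Proposition \ref{local}, and
\[
\|u\|_{L^q_{t,x}(\R\times\R^d;L^\infty(Y))}\le C .
\]
Here $C$ depends only on $d$, $\|u_0\|_\cE$ and the constants in {\rm(Y)} and {\rm(V)}. Moreover there are $u^\pm\in\cE$ such that $\|u(t)-e^{-it\cL}u^\pm\|_\cE\to0$ as $t\to\pm\infty$.
\end{theorem}

\begin{corollary}\label{cor}
All finite energy solutions of the following defocusing equations are global and scatter.
\begin{itemize}
\item[(a)] The quintic NLS on $\R\times\Omega$, where $\Omega\subset\R^2$ is any smooth domain with compact boundary. This includes fibers, and the exterior of finitely many parallel cylinders of any shape.
\item[(b)] The quintic NLS on $\R^3$ with a potential $V(y_1,y_2)$ satisfying {\rm(V)}, for instance a periodic, bounded random, or harmonic one.
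\item[(c)] The cubic NLS on $\R^3$ with a potential $V(y_1)$ satisfying {\rm(V)}.
\end{itemize}
\end{corollary}
For (c), take $d=2$, $Y=\R\times\T$ and data independent of the periodic variable.

The main step is a theorem about vector-valued mass-critical equations. Let $\cH=\cH_0\oplus\cH_1$ be a sum of separable Hilbert spaces and write $v=(v^0,v^1)$. Put $v^\flat=v$ if $d\le2$ and $v^\flat=v^0$ if $d\ge3$. Fix $C_*\ge1$ and $0<\sigma\le p$.

\begin{definition}\label{adm}
Let $v\in C(I;L^2(\R^d;\cH))$ belong to $L^q_{t,x}$ on compact subintervals of $I$, and let $f=(i\partial_t+\Delta)v$. We call $v$ an \emph{admissible solution} if, for almost every $(t,x,x')$ and every $\theta\in\R$,
\begin{align}
&|f^i|\le C_*|v^0|^\sigma|v|^{p-\sigma}|v^i|\qquad(i=0,1),\tag{A1}\\
&\im\la f^1,v^1\ra=0,\qquad \la f^0,v^0\ra=qG\ \text{ with }G\ge0,\tag{A2}\\
&|\tilde f^\flat-f^\flat|\le C_*(|v|^p+|\tilde v|^p)\,|\tilde v^\flat-v^\flat|,\tag{A3}\\
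&|\tilde G-G-\re\la f^0,\tilde v^0-v^0\ra|\le C_*(|v|^p+|\tilde v|^p)\,|\tilde v^\flat-v^\flat|^2.\tag{A4}
\end{align}
Here $v,f,G$ are evaluated at $(t,x)$, while $\tilde v=e^{i\theta}v(t,x')$, $\tilde f=e^{i\theta}f(t,x')$ and $\tilde G=G(t,x')$.
\end{definition}

\begin{theorem}\label{abs}
Every admissible solution satisfies $\|v\|_{L^q(I\times\R^d)}\le C$, where $C$ depends only on $d$, $C_*$, $\sigma$ and the conserved norm $\|v(t)\|_{L^2}$.
\end{theorem}

\begin{remark}
The 2D cubic resonant system of Yang--Zhao \cite{YZ} is admissible, with $v^0=\{u_j\}$ and $v^1=\{\la j\ra u_j\}$; see the first step of Lemma \ref{large}. Theorem \ref{abs} also applies to
\[
i\partial_tu_j+\Delta u_j+(Au)_j=g(t)|u_j|^pu_j
\]
for any self-adjoint $A$ on $\ell^2$ and any measurable $g:\R\to[0,1]$: take $v^0=e^{-itA}u$ and $v^1=0$. This equation need not have a conserved energy.
\end{remark}

\subsection{Background and motivations}
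Three questions lead to \eqref{nls}.

\textbf{(1) NLS on waveguide manifolds.} Hani--Pausader \cite{HP} asked which geometries produce scattering, and proposed volume growth as a criterion. They reduced the quintic equation on $\R\times\T^2$ to a resonant system, which was treated in \cite{CGZ}. For the cubic equation, $\R^2\times\T$ is treated in \cite{YLZ,CGYZ} and $\R^2\times\T^2$ in \cite{Z1,YZ}. Other powers on $\R^d\times\T$ are in \cite{TV2,Z2}, and small data results in \cite{TV1,Luo}. Higher dimensions and other product spaces are listed as open in \cite{YZ}. Theorem \ref{main} covers both.

\textbf{(2) Partial confinement.} Scattering under a harmonic potential in some of the variables was studied in \cite{ACS}. The harmonic case of Corollary \ref{cor}(c) is due to \cite{CGGLS}. As on the torus, that proof uses the explicit spectrum of $H$.

\textbf{(3) Obstacles and potentials.} Large data scattering theorems usually need repulsivity or non-trapping; see \cite{KVZ} for the quintic equation outside a strictly convex obstacle. Theorem \ref{main} shows that no such hypothesis is needed in two of the variables if the others are free. We know of no earlier large data result that allows a general non-decaying potential or a general cylindrical boundary.

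\subsection{Comparison with the periodic case}
There are three new difficulties.

1. \emph{No limiting equation.} On a torus, solutions that are spread out in $x$ are described by averaging the nonlinearity along $e^{-itH}$. Here $H$ may have spectrum of any type and solutions may escape in $y$. The averages then need not converge.

2. \emph{No energy at large scales.} The effective nonlinearity may depend on time. Dodson's argument \cite{D1,D2,D3} uses energy conservation to exclude frequency cascades, and so does its vector-valued version \cite{YLZ,YZ}.

3. \emph{No long time information on $Y$.} Multilinear estimates and major arc kernel bounds are unavailable.

\subsection{Overview of the strategy}
1. \emph{A critical estimate from a small gain.} The embedding $H^1(Y)\subset L^\infty(Y)$ barely fails. A Strichartz estimate on very short intervals, as in \cite{BGT,An}, repairs it globally in time. The splitting of the $TT^*$ kernel follows \cite{HP}.

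2. \emph{Counting weak limits.} Definition \ref{adm} is closed under weak limits. We count concentration events by Bessel's inequality and never use a stability theorem. Weak limits replace perturbation theory in a similar way in Kwak \cite{Kw}. Small scales are controlled by the Euclidean theorems \cite{CKSTT,RV,V}.

3. \emph{Rigidity without energy.} We follow Dodson's scheme of a long time Strichartz estimate and a frequency localized Morawetz estimate. In low dimensions we use the bilinear virial method of \cite{PV}, as in \cite{D2} and in Wang's proof \cite{W} for finite cubic systems, which uses a similar translated norm. Cascades are then excluded by the sign of the Morawetz functional. The scenarios that arise are those of \cite{KTV}.

\subsection{Organization of the paper}
Section 2 fixes notation. Section 3 contains the estimates on $X$ and the local theory. Section 4 reduces Theorem \ref{abs} to almost periodic solutions, Section 5 proves the two main estimates for them, and Section 6 excludes them. Section 7 proves Theorem \ref{main}. The appendix contains further remarks.

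\section{Preliminaries}
\subsection{Notations}
Inner products are linear in the first variable, and $F(z)=|z|^pz$. For $h$ on $Y$ we write $|h|_0=\|h\|_{L^2}$, $|h|_1=\|H^{1/2}h\|_{L^2}$ and $|h|_\infty=\|h\|_{L^\infty}$. Fix a smooth real radial $\phi$, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. Let $P_K=\phi(-i\nabla_x/K)$ and $Q_K=1-P_K$. On $X$ we use $S_1=\phi(\sqrt\cL)$ and $S_N=\phi(\sqrt\cL/N)-\phi(2\sqrt\cL/N)$ for dyadic $N\ge2$.

The symmetries
\[
(gv)(t,x)=\lambda^{d/2}e^{i(\theta+x\cdot\xi-t|\xi|^2)}v\big(\lambda^2(t-t_0),\lambda(x-x_0-2t\xi)\big)
\]
form a group. They act on time intervals, on forcing terms, and unitarily on the data of free solutions. A \emph{frame} is a sequence $g_n$ of symmetries, and $\lambda_n$ is its scale. Two frames are \emph{equivalent} if $g_n^{-1}g_n'$ is bounded. If $g_n^{-1}g_n'$ leaves every compact set, it tends weakly to zero on $L^2$.

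\subsection{Function spaces}
If $z$ takes values in a Hilbert space and $(i\partial_t+\Delta)z=g$ on $I\times\R^d$, the Strichartz and local smoothing estimates give
\begin{equation}\label{str}
\|z\|_{L^\infty L^2}+\|z\|_{L^q}+(K/R)^{1/2}\|Q_Kz\|_{L^2(I\times B_R)}\lesssim\|z(t_0)\|_2+\|g\|_{L^{q'}}
\end{equation}
for every ball $B_R$ of radius $R$. For $d\ge3$ we also use the endpoint estimate in $L^2_tL^{2^*}_x$, $2^*=2d/(d-2)$ \cite{KT}. These estimates apply to $e^{itH}u$ with values in $L^2(Y)$.

Let $U^2(I;\cE)$ be the atomic space whose atoms are $\sum_k1_{I_k}e^{-it\cL}\phi_k$, with disjoint intervals $I_k$ and $\sum\|\phi_k\|_\cE^2=1$. Define $U^2(I;L^2)$ likewise. By \eqref{str} and the embedding $V^{q'}\subset U^2$ \cite{HHK}, a solution of $(i\partial_t-\cL)u=g$ satisfies
\begin{equation}\label{u2}
\|u\|_{U^2(I;\cE)}\lesssim\|u(t_0)\|_\cE+\big\||g|_1+|\nabla_xg|_0\big\|_{L^{q'}_{t,x}} .
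\end{equation}
We put $\|u\|_{Z(I)}=\||u|_\infty\|_{L^q(I\times\R^d)}$ and $\|u\|_{W(I)}=\||u|_1+|\nabla_xu|_0\|_{L^q(I\times\R^d)}$.

\subsection{The interaction Morawetz identity}
Let $w$ be Hilbert-valued, with $w,\nabla w\in C(I;L^2)\cap L^q$ and $(i\partial_t+\Delta)w=g\in L^{q'}$. Put $\rho=|w|^2$, and let $\rho_e(s)$ be the integral of $\rho$ over the hyperplane $x\cdot e=s$. For $\xi=\xi(t)$ and $D=\nabla-i\xi$, set
\begin{gather*}
a=\frac x{|x|}*\rho,\qquad b(x')=\int\frac{x-x'}{|x-x'|}\cdot\im\la Dw,w\ra(x)\,dx,\\
\cM(w)=\int a\cdot\im\la Dw,w\ra\,dx,\qquad \cP(w)=\int_{S^{d-1}}\|\partial_s\rho_e\|_2^2\,de.
\end{gather*}
By antisymmetry $\cM$ does not depend on $\xi$. The following is the identity of \cite{CGT,PV}.

\begin{lemma}\label{mor}
We have $\cP\gtrsim R^{-3}\|\rho\|_1^{-1}(\int_{B_R}\rho)^3$ for every ball $B_R$, and
\[
\frac{d\cM}{dt}\ge c\,\cP+\int\Big(2a\cdot\re\la g,Dw\ra+(\nabla\cdot a)\re\la g,w\ra+2b\im\la g,w\ra\Big)dx .
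\]
\end{lemma}
\begin{proof}
The first claim follows from $\|\rho_e\|_\infty^3\lesssim\|\rho_e\|_1\|\partial_s\rho_e\|_2^2$. For the second we may truncate in frequency. With $j=\im\la\nabla w,w\ra$,
\begin{align*}
\partial_t\rho&=-2\nabla\cdot j+2\im\la g,w\ra,\\
\partial_tj_k&=\tfrac12\partial_k\Delta\rho-2\partial_l\re\la\partial_kw,\partial_lw\ra+2\re\la g,\partial_kw\ra-\partial_k\re\la g,w\ra .
\end{align*}
The terms with $g$ give the stated integral for $\xi=0$, and its two terms linear in $\xi$ cancel. For the others write $x/|x|=c_d\int\operatorname{sgn}(x\cdot e)e\,de$. The direction $e$ contributes $\int(\partial_s\rho_e)^2+4(\rho_eT_e-j_e^2)\,ds$, where $T_e$ and $j_e$ are the hyperplane integrals of $|e\cdot\nabla w|^2$ and $e\cdot j$. Finally $j_e^2\le\rho_eT_e$.
\end{proof}

\section{Estimates on the waveguide}
Elliptic regularity and $|\nabla V_2|\lesssim V_2$ give $\|h\|_{H^2}+|V_2h|_0\lesssim|Hh|_0$ on $D(H)$. Since $|h|_\infty^2\lesssim|h|_0\|h\|_{H^2}$, the projection $\Pi_N=1_{H\le N^2}$ satisfies $|\Pi_Nh|_\infty\lesssim N|h|_0$.

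\begin{lemma}\label{short}
For $N\ge1$ and every interval $S$ of length $\tau$,
\begin{equation}\label{gain}
\Big(\frac1\tau\int_S|e^{-isH}\Pi_Nh|_\infty^6\,ds\Big)^{1/6}\lesssim N\big((N^2\tau)^{-1/6}+N^{-1/12}\big)|h|_0 .
\end{equation}
In particular, for $\tau\ge1$,
\begin{equation}\label{avg}
\Big(\frac1\tau\int_S|e^{-isH}h|_\infty^6\,ds\Big)^{1/6}\lesssim|h|_0^{1/12}|h|_1^{11/12}.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to prove \eqref{gain} for $\tau\le N^{-3/2}$ and $|h|_0=1$. Let $h(s)=e^{-isH}\Pi_Nh$. Take a partition of unity $\chi_j$ subordinate to boundedly overlapping balls $B(y_j,r)$, with $r\sim N^{-1/2}$. On each ball choose a chart into the plane or a half-plane in which the metric is the identity at $y_j$. With the flat Laplacian $\Delta_0$, put $e_j=(i\partial_s+\Delta_0-V_2(y_j))(\chi_jh)$. It is supported in the ball, and
\[
|e_j|\lesssim r(|\nabla^2h|+V_2|h|)+r^{-1}|\nabla h|+r^{-2}|h| .
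\]
Hence $\sum_j\|e_j(s)\|_2^2\lesssim N^3$. The flat Strichartz estimate, after odd reflection in the case of a half-plane, gives
\[
\|h\|_{L^4(S\times Y)}^2\lesssim\sum_j\|\chi_jh\|^2_{L^4(S\times Y)}\lesssim1+\tau^2N^3\lesssim1 .
\]
Since $|h|_\infty^6\lesssim\|h\|_{L^4}^4\|h\|_{H^2}^2$, we get $\int_S|h|_\infty^6\lesssim N^4$, which is \eqref{gain}. For \eqref{avg}, sum $N^{11/12}\min(|h|_0,N^{-1}|h|_1)$ over dyadic $N$.
\end{proof}

\begin{proposition}\label{global}
There are $q_0\in(2,q)$ and $\delta>0$ with the following property. Let $u\in U^2(I;\cE)$ and $c_N=N\|S_Nu\|_{U^2(I;L^2)}$. Then $\|S_Nu(t)\|_{L^q_xL^\infty_y}=b_N(t)+r_N(t)$ with $b_N,r_N\ge0$ and
\begin{equation}\label{br}
\|b_N\|_{L^{q_0}}\lesssim N^{\frac2q-\frac2{q_0}}c_N,\qquad\|b_N\|_{L^\infty}\lesssim N^{\frac2q}c_N,\qquad\|r_N\|_{L^q}\lesssim N^{-\delta}c_N .
\end{equation}
For any set $\mathcal N$ of dyadic numbers,
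\begin{equation}\label{Z}
\Big\|\sum_{N\in\mathcal N}S_Nu\Big\|_{Z(I)}\lesssim\|c_N\|_{\ell^q(\mathcal N)}\le\|c_N\|_{\ell^2}\lesssim\|u\|_{U^2(I;\cE)} .
\end{equation}
\end{proposition}
\begin{proof}
Let $T(t)=N^{-2}e^{-it\cL}P_N^2\Pi_N$. It is bounded from $L^2_xL^1_y$ to $L^2_xL^\infty_y$. The kernel of $\Pi_N$ has $L^2$ norm $O(N)$ in each variable. So the dispersive estimate in $x$, \eqref{gain} and Minkowski's inequality give
\[
\Big(\frac1\tau\int_{|t|\sim\tau}\|T(t)g\|_{L^\infty(X)}^6dt\Big)^{1/6}\lesssim\tau^{-d/2}\big((N^2\tau)^{-1/6}+N^{-1/12}\big)\|g\|_{L^1(X)} .
\]
Put $\theta=1-2/q$, $r=6/\theta>q$, $2/q_0=2/q+\theta/6$ and $\delta=\theta/24$. Interpolation gives
\[
\Big(\frac1\tau\int_{|t|\sim\tau}\|T(t)g\|_{L^q_xL^\infty_y}^rdt\Big)^{1/r}\lesssim\big(N^{\frac4q-\frac4{q_0}}\tau^{-\frac2{q_0}}+N^{-2\delta}\tau^{-\frac2q}\big)\|g\|_{L^{q'}_xL^1_y}.
\]
Now let $g$ depend on time. Put $\gamma(t)=\|g(t)\|_{L^{q'}_xL^1_y}$ and $\gamma^*=(M\gamma^{r'})^{1/r'}$, where $M$ is the maximal operator. H\"older's inequality in $t$ on each dyadic range $|t-s|\sim\tau$ gives
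\[
\iint|\la T(t-s)g(s),g(t)\ra|\,ds\,dt\lesssim\iint\Big(\frac{N^{\frac4q-\frac4{q_0}}}{|t-s|^{2/q_0}}+\frac{N^{-2\delta}}{|t-s|^{2/q}}\Big)\gamma(s)\gamma^*(t)\,ds\,dt .
\]
Since $r'<q'<q_0'$, the maximal and Hardy--Littlewood--Sobolev inequalities bound this by $\big(N^{2/q-2/q_0}\|\gamma\|_{q_0'}+N^{-\delta}\|\gamma\|_{q'}\big)^2$.

By $TT^*$ and duality, $N^{-1}\|e^{-it\cL}P_N\Pi_N\phi\|_{L^q_xL^\infty_y}$ is a sum of two functions, of norms $O(N^{2/q-2/q_0}\|\phi\|_2)$ in $L^{q_0}$ and $O(N^{-\delta}\|\phi\|_2)$ in $L^q$. Since $q_0,q\ge2$, this passes to atoms. As $S_N=P_{2N}\Pi_{2N}S_N$, we obtain the first and third bounds in \eqref{br}. The second is Bernstein's inequality. Finally $(L^{q_0},L^\infty)_{1-q_0/q,\,q}=L^q$ gives $\|\sum b_N\|_q\lesssim\|c_N\|_{\ell^q}$, and the last inequality in \eqref{Z} is clear for atoms.
\end{proof}

\begin{proposition}\label{local}
For $u_0\in\cE$, \eqref{nls} has a unique maximal solution $u\in C(I;\cE)$ whose $Z$ and $W$ norms are finite on compact subintervals. Mass and energy are conserved, and
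\begin{equation}\label{apriori}
\int_I\cP(u(t))\,dt\lesssim\|u\|_{L^\infty\cE}^4,
\end{equation}
where $u$ is regarded as $L^2(Y)$-valued. There is $\eta_1>0$ such that, if $\|u\|_{Z(J)}\le\eta_1$ and $t_0\in J$, then
\begin{gather}
\|u\|_{U^2(J;\cE)}+\|u\|_{W(J)}+\big\||F(u)|_1+|\nabla_xF(u)|_0\big\|_{L^{q'}(J\times\R^d)}\lesssim\|u(t_0)\|_\cE,\label{unit}\\
\big\||u-e^{-i(t-t_0)\cL}u(t_0)|_0\big\|_{L^q(J\times\R^d)}\le\tfrac12\big\||u|_0\big\|_{L^q(J\times\R^d)}.\label{close}
\end{gather}
If $\|u\|_{Z(I)}<\infty$, then $I=\R$ and $u$ scatters.
\end{proposition}
\begin{proof}
We have $|F(u)|_1+|\nabla_xF(u)|_0\lesssim|u|_\infty^p(|u|_1+|\nabla_xu|_0)$ and
\[
|F(u)-F(u')|_0\lesssim(|u|_\infty^p+|u'|_\infty^p)|u-u'|_0 .
\]
By \eqref{str}, \eqref{u2} and \eqref{Z}, on a short interval the Duhamel map preserves a small ball of $Z\cap W$. It contracts this ball in the metric of $L^q_{t,x}L^2_y$, in which the ball is complete. The same estimates give uniqueness, \eqref{unit}, \eqref{close} and the last assertion.

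They also hold uniformly for the nonlinearity $e^{-\ep\cL}F(e^{-\ep\cL}u)$. Letting $\ep\to0$ shows that the energy does not increase, and time reversal gives its conservation.

For \eqref{apriori}, apply Lemma \ref{mor} to $e^{itH}u$. With $G=\frac1q\int_Y|u|^q$ and $\xi=0$, the integral there equals $p\int G\,\nabla\cdot a\ge0$.
\end{proof}

\begin{lemma}[Concentration]\label{conc}
Let $u$ solve \eqref{nls} on $J$, with $\|u\|_{L^\infty\cE}\le A$ and $\|u\|_{Z(J)}=\eta_1$. With $c,R>0$ depending on $A$, one of the following holds.
\begin{itemize}
\item[(I)] There are $N\ge1$, $z_0\in X$ and an interval $J'\subset J$ of length $cN^{-2}$ such that $\|u(t)\|_{L^2(B(z_0,R/N))}\ge c/N$ for $t\in J'$.
\item[(II)] $\||u|_0\|_{L^q(J\times\R^d)}\ge c$.
\end{itemize}
\end{lemma}
\begin{proof}
Constants here depend on $A$. By \eqref{unit} and \eqref{Z}, the frequencies with $c_N\le\ep$ contribute $O(\ep^{1-2/q})$ to $\|u\|_{Z(J)}$, and there are $O(\ep^{-2})$ others. So $\|b_N+r_N\|_q\gtrsim1$ for some $N$. If $\|r_N\|_q\gtrsim1$, then $N\lesssim1$ and Bernstein's inequality in $y$ gives (II).

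Otherwise $\|b_N\|_q\gtrsim1$. Then \eqref{br} gives $|J|\gtrsim N^{-2}$ and $b_N(t_0)\gtrsim N^{2/q}$ for some $t_0\in J$. Since $\|S_Nu\|_{L^2_xL^\infty_y}\lesssim1$, we get $|S_Nu(t_0,z_0)|\gtrsim N^{d/2}$ for some $z_0$.

By finite propagation speed and Bernstein's inequality \cite{ChGT}, the kernel of $S_N$ at $z_0$ has $L^2$ norm $O(N^{(d+2)/2}(1+Nr)^{-2})$ outside $B(z_0,r)$. The Sobolev embedding $\cE\subset L^q(X)$ gives $\|u\|_{L^2(B(z_0,r))}\lesssim r$. Summing over dyadic $r\ge R/N$,
\[
N^{d/2}\lesssim N^{(d+2)/2}\|u(t_0)\|_{L^2(B(z_0,R/N))}+R^{-1}N^{d/2}.
\]
Take $R$ large. For a Lipschitz cutoff $\chi$ we have $|\frac d{dt}\|\chi u\|_2|\le2\|\nabla\chi\|_\infty\|\nabla u\|_2$. So the lower bound persists on the doubled ball for a time $cN^{-2}$.
\end{proof}

\section{Weak limits and almost periodic solutions}
We may take $\cH_0=\cH_1=\ell^2$. Admissibility is preserved by the symmetries, by $v(t)\mapsto\bar v(-t)$, and by unitary maps of $\cH_0$ and $\cH_1$. By (A2), $\|v^0(t)\|_2$ and $\|v^1(t)\|_2$ are conserved, and we write $\|v\|$ for $\|v(t)\|_2$.

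By (A1) and \eqref{str}, there is $\eta_0>0$ such that the $L^q(J)$ norms of $v$ and of $e^{i(t-t_0)\Delta}v(t_0)$, $t_0\in J$, are comparable whenever one of them is at most $\eta_0$. The same continuity argument gives $\|v\|_{L^q}\lesssim\|v\|$ when $\|v^0\|_2^\sigma\|v\|^{p-\sigma}$ is small.

\subsection{Limits in a frame}
Let $v_n$ be defined on $I_n$, and let $f_n=(i\partial_t+\Delta)v_n$. Suppose that $v_n$ is bounded in $L^\infty L^2\cap L^q$ and $f_n$ in $L^{q'}$. Extend $v_n$ to all times by free solutions, so that
\[
v_n(t)=e^{it\Delta}\phi_n-i\int_{-\infty}^te^{i(t-s)\Delta}f_n(s)\,ds .
\]
Given countably many bounded sequences $(h_{n,j})_n$ in $\ell^2$, the Gram--Schmidt process gives unitaries $T_n$ with $T_nh_{n,j}\in\mathbb C^j$. Along a subsequence, all the sequences $T_nh_{n,j}$ then converge in norm. We apply this in $\cH_0$ and $\cH_1$ to the vectors $\iint\psi\,g_n^{-1}v_n\,dx\,dt$, for countably many frames $g_n$ and a countable dense set of test functions $\psi$.

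The functions $P_Kg_n^{-1}v_n$ are equicontinuous, and $Q_Kg_n^{-1}v_n$ is locally small by \eqref{str}. So, after applying unitaries and passing to a subsequence, in each of these frames
\[
g_n^{-1}I_n\to I,\quad g_n^{-1}v_n\to v\text{ in }L^2_{\rm loc},\quad g_n^{-1}f_n\rightharpoonup f\text{ in }L^{q'},\quad g_n^{-1}\phi_n\rightharpoonup\phi\text{ in }L^2 .
\]
Duhamel's formula passes to the limit, and $(g_n^{-1}v_n)(t)\rightharpoonup v(t)$ for every $t$. We call $v|_I$ the \emph{limit in the frame $g_n$}. If it is admissible, then $\|v\|=\|\phi\|_2$.

\begin{lemma}\label{closed}
Let $v_n\to v$ in $L^2_{\rm loc}$ and $f_n\rightharpoonup f$ in $L^{q'}_{\rm loc}$. Suppose the pairs $(v_n,f_n)$ satisfy {\rm(A1)--(A4)}, except that $\im\la f_n^1,v_n^1\ra$ only tends to zero locally in measure. Then $(v,f)$ satisfies {\rm(A1)--(A4)}.
\end{lemma}
\begin{proof}
We may assume that $v_n$ and $\im\la f_n^1,v_n^1\ra$ converge almost everywhere. Then $f_n$ is pointwise bounded by (A1), so $(v,f_n)$ satisfies the conditions up to pointwise errors $o(1)$. For fixed $v$ the conditions are closed and convex in $(f,\tilde f)$. By Mazur's lemma, convex combinations of the tails of $(f_n)$ converge to $f$ almost everywhere.
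\end{proof}

\begin{lemma}\label{bubble}
Let $\|\phi_n\|_{L^2(\R^d;\cH)}\le A$ and $\|e^{it\Delta}\phi_n\|_{L^q(J_n\times\R^d)}\ge\eta$. Along a subsequence there are a frame $g_n$ and unit vectors $e_n$ such that $g_n^{-1}J_n\to J$, $g_n^{-1}\la\phi_n,e_n\ra\rightharpoonup\psi$ and $\|e^{it\Delta}\psi\|_{L^q(J\times\R^d)}\ge c(A,\eta)$.
\end{lemma}
\begin{proof}
Write the singular value decomposition $\phi_n=\sum_j\psi_{n,j}e_{n,j}$, with $e_{n,j}$ orthonormal and $\psi_{n,j}$ orthogonal of decreasing norm. The Strichartz estimate for orthonormal functions \cite{FLLS} states that, with $\beta=\frac{d+2}{d+1}$,
\[
\Big\|\sum_{j>j_0}|e^{it\Delta}\psi_{n,j}|^2\Big\|_{L^{q/2}_{t,x}}\lesssim\Big(\sum_{j>j_0}\|\psi_{n,j}\|_2^{2\beta}\Big)^{1/\beta}\le A^2j_0^{-1/(d+2)} .
\]
Hence $\|e^{it\Delta}\psi_{n,j}\|_{L^q(J_n\times\R^d)}\ge\eta'=\eta'(A,\eta)$ for some $j$.

Apply the scalar linear profile decomposition \cite{MV,CK,BV} to this sequence. It gives weak limits $\psi^l$ in pairwise divergent frames, with $\sum\|\psi^l\|_2^2\le A^2$, a remainder whose free evolution is small in $L^q$, and decoupling in $L^q$. If $J^l$ is the limit of $J_n$ in the $l$-th frame, then
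\[
\eta'^q\lesssim\sum_l\|e^{it\Delta}\psi^l\|_{L^q(J^l\times\R^d)}^q\lesssim A^2\sup_l\|e^{it\Delta}\psi^l\|_{L^q(J^l\times\R^d)}^{q-2}.\qedhere
\]
\end{proof}

\begin{proposition}[Counting]\label{count}
Let $v_n$ be as above, with $\|v_n\|_{L^\infty L^2}\le A$. Let $J_n^1,\dots,J_n^L\subset I_n$ be non-overlapping intervals. Suppose that on each $J_n^k$ the free evolution of $v_n$, or of $v_n^0$, from the left endpoint has $L^q$ norm at least $\eta$. Let $g_n^k$ be the frames given by Lemma \ref{bubble}, and suppose that the limits in these frames are admissible. Let $v_{(1)},\dots,v_{(l)}$ be the limits in one frame from each equivalence class. Then, with $c>0$ independent of $L$,
\[
\|v_{(j)}\|\ge c,\qquad\sum_j\|v_{(j)}\|^2\le\limsup_n\|\phi_n\|_2^2,\qquad\sum_j\|v_{(j)}\|_{L^q}^q\ge cL .
\]
\end{proposition}
\begin{proof}
Pass to a subsequence so that each $(g_n^k)^{-1}g_n^{k'}$ converges or diverges, and so that the vectors $e_n$ of Lemma \ref{bubble} converge. Let $v$ be the limit in the frame $g_n^k$, and let $J^k$ be the limit of $J_n^k$. Let $e^{it\Delta}\phi^k$ be the weak limit of the free evolution of $v_n$ from the left endpoint of $J_n^k$. Duhamel's formula from that endpoint passes to the limit. Hence $\|v\|=\|\phi^k\|_2\gtrsim1$, and
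\[
1\lesssim\|e^{it\Delta}\phi^k\|_{L^q(J^k\times\R^d)}\lesssim\|v\|_{L^q(J^k\times\R^d)}+\|v\|_{L^q(J^k\times\R^d)}^{p+1}.
\]
Equivalent frames give the same limit up to a symmetry, and the corresponding intervals do not overlap. This proves the first and third claims. The second is Bessel's inequality for the weak limits of $\phi_n$ in pairwise divergent frames.
\end{proof}

\subsection{Critical solutions}
Let $\Theta(m)$ be the supremum of $\|v\|_{L^q}$ over admissible solutions with $\|v\|^2\le m$, and let $m_c=\sup\{m:\Theta(m)<\infty\}>0$. Until the end of Section 6 we assume that $m_c<\infty$, and constants may depend on $m_c$. A \emph{critical solution} is an admissible solution on an open interval $(T_-,T_+)$, with $\|v\|^2=m_c$, whose $L^q$ norm is infinite near both endpoints. Let $\Gamma$ be the group of symmetries with $t_0=0$.

\begin{proposition}\label{ps}
Let $v_n$ be admissible, with $\limsup\|v_n\|^2\le m_c$. Suppose that its $L^q$ norms on $t>0$ and on $t<0$ both tend to infinity. After applying elements of $\Gamma$ and unitaries, a subsequence converges in $L^2$, at each time of $(T_-,T_+)\ni0$, to a critical solution $v$. On each compact subinterval the $L^q$ norms of $v_n$ are eventually bounded.
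\end{proposition}
\begin{proof}
Let $J_n^k$, $k\in\mathbb Z$, be consecutive intervals on which $v_n$ has $L^q$ norm $\eta_0$, with $J_n^0$ starting at $0$. Each is defined for large $n$. Take a diagonal subsequence and apply Proposition \ref{count} to $|k|\le L$, for every $L$. The limits are admissible by Lemma \ref{closed}. Let $v$ be the limit in the frame $g_n^0$, defined on the union of the limiting intervals.

If $\|v\|^2<m_c$, then every limit has squared norm at most $m=\max(\|v\|^2,m_c-c^2)<m_c$. Thus $cL\le m_cc^{-2}\Theta(m)^q$ for all $L$, which is false. So $\|v\|^2=m_c$ and all the frames are equivalent. Every $J_n^k$ therefore converges, in the frame $g_n^0$, to an interval on which $v$ has $L^q$ norm $\gtrsim1$. Hence $v$ is critical, and the common endpoint of $J_n^{-1}$ and $J_n^0$ converges to an interior time, which we move to $0$. Weak convergence and convergence of the norms give strong convergence.
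\end{proof}

In particular critical solutions exist. The set $\mathcal K$ of all their values is sequentially compact modulo $\Gamma$ and unitaries, and $\|v^0\|_2\gtrsim1$ on it.

Put $\pi(\phi)=|\int\phi\,e^{-|x|^2}dx|$. By compactness there is $c_0>0$ with $\sup_{\gamma\in\Gamma}\pi(\gamma^{-1}\phi)>2c_0$ on $\mathcal K$. Note that $\pi(\gamma_n\phi)\to0$ whenever $\gamma_n$ diverges. Hence $\mathcal K_0=\{\phi\in\mathcal K:\pi(\phi)\ge c_0\}$ is compact modulo unitaries, and the elements $\gamma$ for which $\gamma\mathcal K_0$ meets $\mathcal K_0$ form a bounded set.

On short intervals, free evolutions of elements of $\mathcal K_0$ are uniformly small in $L^q$ and uniformly close to their data. So a critical solution with $\pi(v(0))\ge2c_0$ stays in $\mathcal K_0$ for $|t|\le\delta_0$, with $\delta_0$ uniform. Iterating in both directions divides the lifespan of any critical solution into intervals $J_k=[t_k,t_{k+1}]$, $k\in\mathbb Z$, with parameters $N_k,\xi_k,x_k$ such that
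\begin{equation}\label{P1}
|J_k|\sim N_k^{-2},\quad N_{k+1}\sim N_k,\quad|\xi_{k+1}-\xi_k|\lesssim N_k,\quad\|v\|_{L^q(J_k\times\R^d)}\sim1 .
\end{equation}
The $t_k$ cannot accumulate inside the lifespan, because $v$ is continuous in $L^2$.

On $J_k$ put $N(t)=N_k$ and $x(t)=x_k+2(t-t_k)\xi_k$. Let $\xi(t)$ interpolate the $\xi_k$ linearly, so that $|\xi'|\lesssim N^3$. There is a bounded nondecreasing function $\nu$ with $\nu(0+)=0$, the same for all critical solutions, such that
\begin{gather}
\|v(t)\|_{L^2(|x-x(t)|>1/(rN(t)))}+\|\hat v(t)\|_{L^2(|\xi-\xi(t)|>N(t)/r)}\le\nu(r),\label{P2}\\
\|v\|_{L^q(I\times\R^d)}\le\nu\Big(\int_IN^2\Big)\qquad\text{if }\int_IN^2\le1.\label{P3}
\end{gather}
The value $v(t)$ determines $N(t)$ up to a bounded factor. We put $\Lambda(I)=\int_IN^3\,dt$. By \eqref{P1},
\begin{equation}\label{sumN}
\sum_{J_k\cap I\ne\emptyset}N_k\lesssim\Lambda(I)+\inf_IN .
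\end{equation}

\section{Long time Strichartz estimate and frequency localized interaction Morawetz estimate}
Fix a critical solution and put $\omega=|v|^p$. In Sections 5 and 6 we then write $v,f$ for $v^\flat,f^\flat$. Thus $|f|\lesssim\omega|v|$, and $\omega=|v|^p$ still holds if $d\le2$. All constants are uniform over critical solutions.

\subsection{Weighted norms}
For a compact interval $I$ let
\[
\|z\|_{\sY(I)}^2=\sup_{h\in\R^d}\int_I\int\omega(t,x+h)|z(t,x)|^2dx\,dt,\qquad\|g\|_{\sY'}=\sup_{\|z\|_\sY\le1}\int_I\int|g||z|\,dx\,dt .
\]
Let $\sX=\sY$ if $d\le2$, and $\sX=L^2_tL^{2^*}_x$ if $d\ge3$. These norms are translation invariant and monotone in $|z|$. So they are controlled under convolution with time-dependent kernels that are dominated by a fixed finite measure. By H\"older's inequality,
\begin{equation}\label{Y}
\|\omega(\cdot+h)z\|_{\sY'}\le\|z\|_\sY\lesssim\|z\|_\sX,\qquad\|z\|_\sY\le\|\omega\|_{L^{q/p}}^{1/2}\|z\|_{L^q}.
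\end{equation}
Let $P^t_K$ and $Q^t_K$ be the multipliers $P_K$ and $Q_K$ centered at $\xi(t)$. Put $D=\nabla-i\xi(t)$ and $\delta_hz=e^{-ih\cdot\xi(t)}z(\cdot+h)-z$. If $k_K$ is the kernel of $P_K$, then $Q^t_Kz=-\int k_K(h)\,\delta_hz\,dh$. Define
\[
\cB_\sY(K,I)=\sum_{j\ge0}2^{-j}\|Q^t_{2^{-j}K}v\|_{\sY(I)},
\]
and $\cB_\sX$ likewise. Note that $\cB(K/2,I)\le2\cB(K,I)$. Decomposing $v$ dyadically around $\xi(t)$ and using (A3), we get
\begin{equation}\label{diff}
\|\delta_hf\|_{\sY'}\lesssim\|\delta_hv\|_\sY\lesssim\la Kh\ra\cB_\sY(K,I),\qquad\|Q_K^tf\|_{\sY'}\lesssim\cB_\sY(K,I).
\end{equation}

Suppose now that $|\xi(t)|\le K/100$ on $I$, and let $w=P_Kv$ and $\cB=\cB_\sY(K,I)$. Then $Q^t_{K/4}$ is the identity on frequencies $|\xi|\ge K$, so
\begin{equation}\label{fixed}
\|Q_Kv\|_\sY+\|Q_Kf\|_{\sY'}+K^{-1}\|Dw\|_\sY\lesssim\cB,\qquad\|Dw\|_\sX\lesssim K\cB_\sX(K,I).
\end{equation}
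If $d\le2$, then $p\ge2$, and Jensen's inequality bounds both $|w|^p$ and $|Q_Kv|^p$ by averages of translates of $\omega$. Using $A^pB^2\le A^2(A^p+B^p)$, we obtain in this case
\begin{equation}\label{low}
\|Q_Kv\|_{L^q}^q+\sup_h\int_I\int|Q_Kv|^p(t,x+h)\,|w|^2\,dx\,dt\lesssim\cB^2 .
\end{equation}

\begin{lemma}\label{flux}
In this situation let $b(t,x)$ be real, with $|b|\le\beta_0$ and $\|(b(\cdot+h)-b)w\|_\sY\le\la Kh\ra^3\beta_1$ for all $h$. Then
\[
\|Q^t_{K/4}(bw)\|_\sY+\|Q^t_{K/4}(bf)\|_{\sY'}\lesssim\beta_0\cB+\beta_1,\qquad\Big|\int_I\int b\im\la P_Kf,w\ra\Big|\lesssim\cB(\beta_0\cB+\beta_1).
\]
The second bound also holds with $f^0,w^0$ in place of $f,w$.
\end{lemma}
\begin{proof}
We have $|\delta_h(bz)|\le\beta_0|\delta_hz|+|b(\cdot+h)-b|\,|z|$ and $|f|\lesssim\omega(|w|+|Q_Kv|)$. So the first bound follows from \eqref{Y}--\eqref{fixed}. By (A2),
\[
\im\la P_Kf,w\ra=-\im\la Q_Kf,w\ra-\im\la f,Q_Kv\ra .
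\]
After multiplying by $b$ and integrating in $x$, we may replace $bw$ and $bf$ by their images under $Q^t_{K/4}$.
\end{proof}

\subsection{Long time Strichartz estimate}
\begin{lemma}\label{key}
For every $\kappa\in(0,1)$ there is a dyadic $\ep>0$ with the following property. Suppose that
\[
\Lambda(I)+\sup_I\big(N(t)+|\xi(t)-\xi_0|\big)\le\ep^2K,\qquad\cB_\sY(\ep K,I)\le\ep .
\]
Let $(i\partial_t+\Delta)z=g\in L^{q'}$, with $z\in C(I;L^2)$ of frequency $|\xi-\xi_0|\ge K$. Then for $t_0\in I$, with a constant independent of $\kappa$,
\[
\|z\|_{L^\infty L^2}+\|z\|_\sX+\kappa^{-1}\|z\|_\sY\lesssim R_0:=\|z(t_0)\|_2+\|g\|_{\sY'} .
\]
\end{lemma}
\begin{proof}
By a Galilean transformation we take $\xi_0=0$.

\textbf{Case $d\ge3$.} By duality in \eqref{Y}, $\|g\|_{\sY'}$ controls the norm of $g$ dual to $\sX$, and also its $L^{q'}$ norm on each $J_k\cap I$. The endpoint Strichartz estimate bounds the first two terms. By \eqref{P2} and Bernstein's inequality, on $J_k$ we have
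\[
\omega\le\omega_1+C_\kappa N_k^2\,1_{|x-x(t)|\le C_\kappa/N_k},\qquad\|\omega_1(t)\|_{d/2}\le\kappa^2 .
\]
Apply the local smoothing estimate in \eqref{str} in the frame moving with $x(t)$. Together with \eqref{sumN} it gives
\[
\|z\|_\sY^2\lesssim\kappa^2R_0^2+C'_\kappa\sum_{J_k\cap I\neq\emptyset}\frac{N_k}KR_0^2\lesssim(\kappa^2+C_\kappa'\ep^2)R_0^2 .
\]

\textbf{Case $d\le2$.} We first allow frequencies $|\xi|\ge K/2$ and forcing $g=g_1+g_2$. Put
\[
R^2=\|z\|_{L^\infty L^2}^2+\|g_1\|_{\sY'}\|z\|_\sY+\|g_2\|_{L^{q'}}\|z\|_{L^q}.
\]
We claim that
\begin{equation}\label{claim}
\|z\|_\sY^2\lesssim\ep\big(R^2+\|z\|_{L^q}^2\big).
\end{equation}
Let $\lambda=\ep K$ and $w=P_\lambda v$, so that $\omega\lesssim|w|^p+|Q_\lambda v|^p$. By \eqref{low}, the second term contributes $O(\ep\|z\|_{L^q}^2)$.

For the first term, split $z$ into pieces indexed by dyadic $K'\ge K/2$ and $e\in\{\pm e_j\}$, with frequency $\xi\cdot e\ge K'/4$. This can be done by multipliers with uniformly integrable kernels. Let $\zeta$ be any translate of one piece, say with $e=e_1$. Let $\rho_\zeta,\rho_w$ be the integrals of $|\zeta|^2,|w|^2$ in $x_2$, with no integration if $d=1$. Put $\mu(s)=\lambda\la\lambda s\ra^{-2}$, $\chi(s)=\int_{-\infty}^s\mu$, and
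\[
\mathcal I(t)=\iint\chi(x_1-x_1')|\zeta(x)|^2|w(x')|^2dx\,dx',\qquad\cQ=\int_I\int(\mu*\rho_\zeta)\rho_w\,dx_1dt .
\]
The terms of $\mathcal I'$ without forcing are
\[
2\iint\mu(x_1-x_1')\im\la(\partial_{x_1}+\partial_{x_1'})\Psi,\Psi\ra\,dx\,dx',\qquad\Psi=\zeta(x)\otimes\overline{w(x')}.
\]
The weight is constant in the direction of differentiation, and $\Psi$ has frequency at least $K'/8$ in that direction. By Plancherel's theorem, the time integral of these terms is $\gtrsim K'\cQ$. The boundary values of $\mathcal I$ and the forcing of $\zeta$ contribute $O(R^2)$.

The forcing of $w$ is estimated by Lemma \ref{flux}, with $b(x')=\int\chi(x_1-x_1')|\zeta(x)|^2dx$. Here $\beta_0\lesssim R^2$, and we may take $\beta_1\sim\lambda^{-1}\|(\mu*\rho_\zeta)w\|_\sY$. Since $\mu*\rho_\zeta\lesssim\lambda R^2$ and $\omega\lesssim\lambda^2+|Q_\lambda v|^p$, \eqref{low} gives $\beta_1\lesssim R(\lambda\cQ)^{1/2}+\ep R^2$. Altogether $K'\cQ\lesssim R^2+R(\lambda\cQ)^{1/2}$, so $\cQ\lesssim R^2/K'$.

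The frequency localization of $w$ gives $|w(x)|^p\lesssim\lambda(\mu*\rho_w)(x_1)$ for $d=1,2$. Hence $\int_I\int|w|^p|\zeta|^2\lesssim(\lambda/K')R^2$. Summing the square roots over the pieces proves \eqref{claim}.

With $g_1=0$, \eqref{claim} and \eqref{str} give $\|z\|_\sY\lesssim\|z(t_0)\|_2+\|g_2\|_{L^{q'}}$. Apply this to the adjoint problem with forcing $Q_{K/2}\Phi$, $\Phi\in L^{q'}$. By duality, the function $z$ of the lemma satisfies $\|z\|_{L^q}\lesssim R_0$. Also $\|z\|^2_{L^\infty L^2}\le R_0^2+2R_0\|z\|_\sY$. Now \eqref{claim} with $g_2=0$ gives $\|z\|_\sY\lesssim\ep^{1/2}R_0$.
\end{proof}

\begin{theorem}[Long time Strichartz estimate]\label{lts}
There are $c_1>0$ and a bounded nondecreasing function $\beta$ with $\beta(0+)=0$ such that
\[
\cB_\sX(K,I)\le\beta\Big(\sup_IN/K\Big)\qquad\text{whenever }\Lambda(I)\le c_1K .
\]
\end{theorem}
\begin{proof}
We choose $\kappa$ small, then $\ep$ from Lemma \ref{key}, and then $c_1$ small. Fix a compact interval $[T_0,T]$ and let
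\[
\alpha(T)=\sup\big\{\|Q^t_Kv\|_{\sY(I)}:K>0,\ I\subset[T_0,T],\ \Lambda(I)\le c_1K\big\}.
\]
This function is continuous and vanishes at $T_0$. An interval with $\Lambda(I)\le c_1K$ splits into $2^j$ intervals with $\Lambda\le c_12^{-j}K$. Hence $\cB_\sY(K,I)\le\sum_j2^{-j/2}\alpha\le4\alpha$.

Suppose that $\alpha\le\ep^2/16$, and let $\Lambda(I)\le c_1K$. If $\inf_IN\le c_1^{1/2}K$, let $t_0$ attain the infimum and take $\xi_0=\xi(t_0)=0$. By \eqref{sumN}, Lemma \ref{key} applies to $z=Q_{K/4}v$, with $K/4$ in place of $K$. We have $Q_K^tv=Q_K^tz$ and $Q_{K/4}=Q_{K/4}Q^t_{K/16}$. So \eqref{P2} and \eqref{diff} give
\begin{equation}\label{rec}
\|Q^t_Kv\|_\sX+\kappa^{-1}\|Q^t_Kv\|_\sY\lesssim\nu\big(16\inf_IN/K\big)+\cB_\sY(K,I).
\end{equation}
If instead $\inf_IN>c_1^{1/2}K$, then $\int_IN^2\le c_1^{1/2}$. In this case \eqref{P3} gives $\|Q_K^tv\|_\sY\lesssim\nu(c_1^{1/2})$ and $\|Q_K^tv\|_\sX\lesssim1$.

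Thus $\alpha\le C\kappa\alpha+C\nu(16c_1^{1/2})$, which improves to $\alpha\le\ep^2/32$. By continuity this bound holds for all $T$, and so \eqref{rec} holds unconditionally in the first case.

Let $\alpha_1(r)$ be the supremum of the left side of \eqref{rec} over all critical solutions and all $I,K$ with $\Lambda(I)\le c_1K$ and $\sup_IN\le rK$. It is bounded, and for $r\le c_1^{1/2}$,
\[
\alpha_1(r)\lesssim\nu(16r)+\kappa\sum_{j\ge0}2^{-j/2}\alpha_1(2^jr).
\]
Hence $\alpha_1(0+)=0$. Take $\beta(r)=\sum_j2^{-j/2}\alpha_1(2^jr)$.
\end{proof}

\subsection{Frequency localized interaction Morawetz estimate}
\begin{theorem}\label{flm}
Let $|\xi(t)|\le K/100$ on $I=[t_0,t_1]$, and let $\sup_IN/K$ be small. Then
\[
\cM(P_Kv^0(t_1))-\cM(P_Kv^0(t_0))\ge c\Lambda(I)-CK\cB_\sX(K,I)^2 .
\]
\end{theorem}
\begin{proof}
Let $w=P_Kv$ and $\cB=\cB_\sX(K,I)$. Apply Lemma \ref{mor} to $w^0$, with $g=P_Kf^0$. By \eqref{P2} and $\|v^0\|_2\gtrsim1$ we have $\cP(w^0)\gtrsim N(t)^3$. It remains to bound the three terms containing $g$ from below by $-CK\cB^2$.

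\emph{Step 1: the weights.} We have $|a|+K^{-1}|b|\lesssim1$ and
\[
|\nabla a|+K^{-1}|\nabla b|\lesssim\Xi:=(\Delta|x|)*\big(|w|^2+K^{-2}|Dw|^2\big)\lesssim K .
\]
We claim that
\begin{equation}\label{Xi}
\sup_h\|\Xi(\cdot+h)\,w\|_\sY\lesssim K\cB .
\end{equation}
We use $\|Dw\|_r\lesssim K\|w\|_r$, $|\nabla|w||\le|Dw|$, and the Hardy--Littlewood--Sobolev and Gagliardo--Nirenberg inequalities.

For $d\ge3$, put $\frac1{r_1}=\frac12-\frac6{5d}$ and $\frac1{r_2}=\frac12-\frac2{5d}$. Then
\[
\|\Xi(\cdot+h)w\|_{2^*}\le\|\Xi\|_{5d}\|w\|_{r_1}\lesssim\|w\|_{r_2}^2\|w\|_{r_1}\lesssim\|w\|_2^2\|Dw\|_{2^*},
\]
and \eqref{fixed} applies. For $d\le2$, use $\omega\lesssim|w|^p+|Q_Kv|^p$. By \eqref{low}, the second term contributes $O(K^2\cB^2)$ to the square of \eqref{Xi}. At a fixed time the first contributes at most a constant times
\[
\|w\|_{10}^{10}\quad(d=1),\qquad\big\||w|^2\big\|_4^2\big\||w|^2\big\|_{4/3}^2\quad(d=2).
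\]
Both are $\lesssim\|w\|_2^4\int|w|^p|\nabla|w||^2$, whose time integral is $\lesssim\|Dw\|_\sY^2$. This proves \eqref{Xi}.

So Lemma \ref{flux} applies to $a$ and to $K^{-1}b$, with $\beta_0\lesssim1$ and $\beta_1\lesssim\cB$. In particular the term containing $b$ is $O(K\cB^2)$.

\emph{Step 2: the momentum terms.} By \eqref{fixed} and \eqref{Xi}, we may replace $g$ by $f^0$ in the other two terms, at a cost $O(K\cB^2)$. At the same cost we replace $w^0$ by $v^0$ in the term containing $\nabla\cdot a$. By (A2), that term becomes $q\iint G\,\nabla\cdot a$.

Next write $Dw=DP^t_{4K}v+z$. Here $z$ has frequency $|\xi|\ge K$, and $\|z\|_\sY\lesssim K\cB$. By the first bound in Lemma \ref{flux}, $z$ contributes $O(K\cB^2)$. Let $k=k_{4K}$, which is real. Then $DP^t_{4K}v=\int\nabla k(h)\,\delta_{-h}v\,dh$, so (A4) and \eqref{diff} give
\[
\big\|\re\la f^0,DP^t_{4K}v^0\ra-\nabla k*G\big\|_{L^1(I\times\R^d)}\lesssim K\cB^2 .
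\]
Since $a$ has frequency at most $4K$, we have $k*a=a$. The two terms therefore add up to $(q-2)\iint G\,\nabla\cdot a+O(K\cB^2)$, and $G\,\nabla\cdot a\ge0$.
\end{proof}

\begin{corollary}\label{M}
For every compact interval $I$ in the lifespan, $\Lambda(I)\lesssim\sup_IN$.
\end{corollary}
\begin{proof}
Rescale so that $N\le1$ on $I$, and arrange that $\xi$ vanishes at its left endpoint. Let $K=C\Lambda(I)$, with $C$ a fixed large constant. As $K\to\infty$, \eqref{P2} gives $|\cM(P_Kv^0)|\lesssim\|DP_Kv\|_2=o(K)$, and Theorem \ref{lts} gives $\cB_\sX(K,I)=o(1)$, both uniformly. Theorem \ref{flm} then gives $K\lesssim o(K)$. So $K$ is bounded.
\end{proof}

\section{The rigidity theorem}
\begin{lemma}\label{cascade}
Suppose that $N$ is bounded as $t\to T_+$, and put $\Lambda_+(t)=\Lambda([t,T_+))$. Then $\Lambda_+(t)<\infty$, and $\xi(t)$ has a limit $\xi_+$ at $T_+$. For every $t\in(T_-,T_+)$,
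\[
\|(\nabla-i\xi_+)v(t)\|_2\lesssim\Lambda_+(t),\qquad\cM(v^0(t))<0 .
\]
\end{lemma}
\begin{proof}
Corollary \ref{M} gives $\Lambda_+<\infty$. Hence $N(t)\to0$ and $\xi(t)$ converges. We take $\xi_+=0$.

Fix $t_0$ and a small $\kappa$. Let $K=C\Lambda_+(t_0)$ with $C$ large, and let $I=[t_0,T]$. By Theorem \ref{lts}, $\cB_\sX(K,I)\lesssim1$ and the hypotheses of Lemma \ref{key} hold, uniformly in $T$. We apply that lemma to $z=Q_K\tau_hv$, where $\tau_hv=v(\cdot+h)-v$.

Since $\tau_h=e^{ih\cdot\xi(t)}\delta_h+(e^{ih\cdot\xi(t)}-1)$ and $|\xi(t)|\le K$, \eqref{diff} and \eqref{fixed} give
\[
\|Q_K\tau_hf\|_{\sY'}\lesssim\|\delta_hv\|_\sY+K|h|\lesssim\|z\|_\sY+|h|\,\|DP_Kv\|_\sY+K|h|\lesssim\|z\|_\sY+K|h| .
\]
Absorbing $\|z\|_\sY$, we get $\|z\|_{L^\infty L^2}+\|z\|_\sX\lesssim\|z(T)\|_2+K|h|$. By \eqref{P2}, $\|z(T)\|_2\to0$ as $T\to T_+$. Dividing by $|h|$ gives $\|\nabla v(t_0)\|_2\lesssim K$.

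Averaging the bound on $\|z\|_\sX$ in $h$ gives $\|Q_{K'}v\|_{\sX(I)}\lesssim K/K'$ for $K'\ge2K$. So $K'\cB_\sX(K',I)^2\to0$ as $K'\to\infty$. Letting $K'\to\infty$ in Theorem \ref{flm},
\[
\cM(v^0(T))-\cM(v^0(t_0))\ge c\Lambda([t_0,T]).
\]
Finally $|\cM(v^0(T))|\lesssim\|\nabla v(T)\|_2\to0$ as $T\to T_+$.
\end{proof}

\begin{theorem}\label{rigid}
There is no critical solution. Consequently $m_c=\infty$, and Theorem \ref{abs} holds.
\end{theorem}
\begin{proof}
\textbf{Step 1: $N$ cannot be bounded.} Time reversal changes the sign of $\cM$. If $N$ were bounded on the whole lifespan, Lemma \ref{cascade} would give both $\cM<0$ and $\cM>0$.

It follows that there is $n_0$ such that no critical solution has an index $k$ with $N_j\le N_k$ for all $|j-k|\le n_0$. Otherwise we normalize $t_k=0$ and $N_k=1$ and let $n_0\to\infty$. Proposition \ref{ps} and \eqref{P1} then give a critical solution with $N\lesssim1$. So the maximum of $N_k$ over any range of indices is attained within $n_0$ of an end, and
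\begin{equation}\label{qc}
N_k\lesssim N_{k_1}+N_{k_2}\qquad(k_1\le k\le k_2).
\end{equation}

\textbf{Step 2: reduction to a self-similar solution.} Among $2n+1$ consecutive indices choose one with the largest $N_k$. At least $n$ of the indices lie on one side of it. Reversing time if necessary, normalizing, and letting $n\to\infty$, we obtain a critical solution for which $N$ is bounded as $t\to T_+$.

For this solution $N_k\to0$ as $k\to\infty$. So \eqref{qc} gives $N_j\lesssim N_k$ for all $j\ge k$, and Corollary \ref{M} gives $\sum_{j\ge k}N_j\sim N_k$. These sums therefore grow geometrically as $k\to-\infty$. Hence $N(t)\to\infty$ as $t\to T_-$, and
\begin{equation}\label{int}
\int_{T_-}^{t_0}\Lambda_+(t)\,dt\lesssim\sum_{k<0}N_k^{-1}<\infty .
\end{equation}

\textbf{Step 3: the self-similar solution cannot expand.} Take $\xi_+=0$, let $\rho=|v^0|^2$, and put
\[
\mathcal W_R(t)=\iint\min(|x-x'|,R)\,\rho(t,x)\rho(t,x')\,dx\,dx' .
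\]
By \eqref{P2}, $\mathcal W_R(t)\to0$ as $t\to T_-$. Local conservation of mass and Lemma \ref{cascade} give $|\mathcal W_R'|\lesssim\Lambda_+$, uniformly in $R$, and $\mathcal W_R'\to4\cM(v^0)$ as $R\to\infty$. By \eqref{int} and dominated convergence,
\[
0\le\lim_{R\to\infty}\mathcal W_R(t_0)=4\int_{T_-}^{t_0}\cM(v^0(t))\,dt<0 .
\]
This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}
By Proposition \ref{local}, it suffices to bound $\|u\|_{Z(I)}$ on compact intervals in terms of $A\ge\|u\|_{L^\infty\cE}$. Suppose this fails along a sequence $u_n$. The surface and the potential may depend on $n$, with uniform constants in (Y) and (V); we suppress this dependence.

Fix a large integer $L$. Divide time into intervals on which $\|u_n\|_Z=\eta_1$. Their number tends to infinity. By \eqref{apriori} we can choose $L$ consecutive ones, $J_n^1,\dots,J_n^L$, whose union $I_n$ satisfies
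\begin{equation}\label{nomor}
\int_{I_n}\cP(u_n(t))\,dt\to0 .
\end{equation}
Along a subsequence, each $J_n^k$ satisfies the same alternative of Lemma \ref{conc} for all $n$. We show that each alternative occurs for at most $C(A)$ values of $k$. This is a contradiction when $L>2C(A)$.

\subsection{Large-scale concentration}
Identify $h\in D(H^{1/2})$ with $(h,H^{1/2}h)\in L^2(Y)\oplus L^2(Y)$. Put $v_n=e^{itH}u_n$ and $F_s(h)=e^{isH}F(e^{-isH}h)$. Then $(i\partial_t+\Delta_x)v_n=f_n:=F_t(v_n)$, and \eqref{unit} gives the bounds required in Section 4.1.

\begin{lemma}\label{large}
The limit of $v_n$ in any frame with $\lambda_n\to0$ is admissible. Here $\sigma=p/12$, and $C_*$ depends only on $d$ and the constants in {\rm(Y)} and {\rm(V)}.
\end{lemma}
\begin{proof}
\emph{Step 1: averaged nonlinearities.} Let $F_S(h)$ be the mean of $F_s(h)$ over an interval $S$ with $|S|\ge1$. Put $\mathcal G(h)=\frac1q\int_Y|h|^q$ and $m=|h|_\infty+|\tilde h|_\infty$. Then $|F(h)|_i\lesssim|h|_\infty^p|h|_i$ for $i=0,1$, and
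\begin{gather*}
|F(\tilde h)-F(h)|_0\lesssim m^p|\tilde h-h|_0,\qquad|\mathcal G(\tilde h)-\mathcal G(h)-\re\la F(h),\tilde h-h\ra|\lesssim m^p|\tilde h-h|_0^2,\\
|F(\tilde h)-F(h)|_1\lesssim m^p|\tilde h-h|_1+m^{p-1}|\tilde h-h|_\infty|h|_1\qquad(d\le2).
\end{gather*}
Apply these to $e^{-isH}h$ and $e^{-isH}\tilde h$, and average using \eqref{avg}. We find that the pairs $(h,F_S(h))$ and $(\tilde h,F_S(\tilde h))$ satisfy (A1)--(A4), apart from the first identity in (A2). Up to sign, $\im\la H^{1/2}F_s(h),H^{1/2}h\ra$ is the derivative of $\mathcal G(e^{-isH}h)$. So that identity holds with an error $O(|h|_1^q/|S|)$.

\emph{Step 2: freezing the slow variables.} Let $h_n=g_n^{-1}v_n$. Its forcing is $F_{s_n(t)}(h_n)$, where $s_n(t)=t_n+\lambda_n^{-2}t$. Work on a compact box $B$ inside the limiting spacetime slab. Let $\bar h_n$ be the average of $h_n$ over the cubes of a grid of side $\ep$. Below, ``small'' refers to the limit $n\to\infty$ followed by $\ep\to0$.

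Since $h_n$ converges in $L^2(B)$ up to unitaries, $|h_n-\bar h_n|_1$ is small in $L^2(B)$. We claim that $|e^{-is_nH}(h_n-\bar h_n)|_\infty$ is small in measure. For the part $\Pi_N(h_n-\bar h_n)$, with $N$ fixed, this follows from Bernstein's inequality. The part $(1-\Pi_N)\bar h_n$ contributes $O(N^{-1/12})$ in $L^2(B)$, by \eqref{gain} on each cube. For $(1-\Pi_N)h_n$, apply \eqref{br} to $(1-\Pi_N)u_n$. After rescaling, the functions $b_M$ and $r_M$ have total norms
\[
O_L\big(\lambda_n^{2/q_0-2/q}\big)\ \text{ in }L^{q_0}_t,\qquad O_L(N^{-\delta})\ \text{ in }L^q_t .
\]
Letting $N\to\infty$ last proves the claim.

The map $F$ is uniformly continuous from bounded sets of $L^\infty\cap D(H^{1/2})$ to $D(H^{1/2})$. Hence $F_{s_n}(h_n)-F_{s_n}(\bar h_n)$ is small in measure. It is bounded in $L^{q'}(B)$, by \eqref{unit}, \eqref{avg} and $pq'\le6$. So it is small in $L^1(B)$.

Replacing $F_{s_n}(\bar h_n)$ by its time average on each cube changes its pairing with a test function by $O(\ep)$. This average is $F_S(\bar h_n)$ with $|S|=\ep\lambda_n^{-2}$, and $S$ is the same for cubes over the same time interval. So if $\ep=\ep_n\to0$ slowly enough, $\bar h_n$ converges to the limit $v$ and $F_S(\bar h_n)$ converges weakly to its forcing. Step 1 and Lemma \ref{closed} complete the proof.
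\end{proof}

Consider the intervals of type (II). By \eqref{close}, Lemma \ref{bubble} applies on each of them to the free evolution of $v_n^0$. We claim that the resulting frame has $\lambda_n\to0$.

Suppose instead that $\lambda_n\gtrsim1$ along a subsequence. Passing to the frame multiplies $\int\cP\,dt$ by $\lambda_n^{-1}$. So \eqref{nomor} and the first claim of Lemma \ref{mor} give $g_n^{-1}v_n^0\to0$ locally in $L^2$. Since $|f_n^0|\le|u_n|_\infty^p|v_n^0|$, the rescaled forcing $f_n^0$ tends weakly to zero. By Duhamel's formula so does the free evolution of $v_n^0$, which contradicts Lemma \ref{bubble}.

Thus Lemma \ref{large} and Proposition \ref{count} apply. There are at most $C(A)$ equivalence classes, and by Theorem \ref{abs} each limit has $L^q$ norm at most $C(A)$. Hence at most $C(A)$ intervals are of type (II).

\subsection{Small-scale concentration}
We use the following theorem \cite{CKSTT,RV,V}. A solution of $i\partial_tU+\Delta U=F(U)$ on $\R^{d+2}$ in $C_t\dot H^1\cap L^{2(d+4)/d}$ conserves energy, and its $L^{2(d+4)/d}$ spacetime norm is bounded in terms of the energy.

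Each interval of type (I) gives parameters $(N_n,t_n,z_n)$, with $t_n\in J'$ and $z_n=(x_n,y_n)$. By Lemma \ref{mor} it contributes $\gtrsim N_n^{-5}$ to \eqref{nomor}. So $N_n\to\infty$. Since $\int V|u_n|^2\le A^2$, we also have $V(y_n)\lesssim N_n^2$, and we may assume $N_n^{-2}V(y_n)\to\varsigma\ge0$. Call two such sequences equivalent if
\[
|\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_n\dist(z_n,z_n')
\]
is bounded. Along a subsequence this quantity is bounded or tends to infinity, for each pair.

\textbf{Step 1: each class contains at most $C(A)$ intervals.} Take a chart centered at $y_n$ in which the metric is the identity at that point. Put
\[
U_n(t,z)=N_n^{-d/2}u_n(t_n+N_n^{-2}t,\,z_n+N_n^{-1}z).
\]
The domains converge to $\R^{d+2}$ or to a half-space, the metrics converge to the flat one, and the time intervals converge to an interval $I$. The $U_n$ are bounded in $L^\infty H^1_{\rm loc}$, and $\partial_tU_n$ is bounded in $L^\infty H^{-1}_{\rm loc}$. So a subsequence converges in $C_tL^2_{\rm loc}$, including at finite endpoints of $I$, to a solution of
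\[
i\partial_tU+\Delta U-\varsigma U=F(U),\qquad\|\nabla U(t)\|_2^2+\varsigma\|U(t)\|_2^2\lesssim A^2 .
\]
In the case of a half-space, $U$ vanishes on the boundary and we extend it oddly.

By Fatou's lemma, $U\in L^q_{t,x}L^\infty_y$ and $\nabla U\in L^q_{t,x}L^2_y$. So $\nabla F(U)\in L^{q'}_{t,x}L^2_y$. As in \eqref{u2}, it follows that $U\in C_t\dot H^1\cap L^{2(d+4)/d}$, and that $e^{-it(\Delta-\varsigma)}U(t)$ has a limit $\psi$ in $\dot H^1$ as $t\downarrow\inf I$.

The Euclidean theorem, applied to $e^{i\varsigma t}U$, bounds $\|U\|_{L^{2(d+4)/d}}$ by $C(A)$. By (I), each interval of the class contributes at least $c(A)$ to this norm, and these contributions occur on non-overlapping time intervals. This proves the claim. By (I), energy conservation and the Sobolev inequality, we also have $\|\nabla\psi\|_2\ge c(A)$.

\textbf{Step 2: each class is visible in the initial data.} Let $(\cdot,\cdot)_\varsigma=\la\nabla\cdot,\nabla\cdot\ra+\varsigma\la\cdot,\cdot\ra$ on the limiting domain. Choose a test function $\varphi$ in its interior with $(\varphi,\varphi)_\varsigma=1$ and $|(\psi,\varphi)_\varsigma|\ge c(A)$. Put $\varphi_n(z)=N_n^{d/2}\varphi(N_n(z-z_n))$ and $e_n=e^{it_n\cL}\varphi_n$, so that $\|e_n\|_\cE\to1$. Translating time, assume that $\inf I_n=0$. We claim that
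\begin{equation}\label{vis}
\la u_n(0),e_n\ra_\cE\to(\psi,\varphi)_\varsigma .
\end{equation}
Let $\tau_n\in I_n$ correspond to a finite time $\tau\le0$ of $\bar I$. The compactness argument of Step 1 applies also to the linear equation, and gives
\[
\la e^{i\tau_n\cL}u_n(\tau_n),e_n\ra_\cE\to\big(e^{-i\tau(\Delta-\varsigma)}U(\tau),\varphi\big)_\varsigma .
\]
If $\inf I$ is finite, take $\tau_n=0$. Otherwise, note that $\varphi_n$ is supported in an $x$-ball of radius $O(N_n^{-1})$. The dispersive estimate in $x$ gives
\[
\big\||e^{-it\cL}\varphi_n|_1+|\nabla_xe^{-it\cL}\varphi_n|_0\big\|_{L^q_x}\lesssim(N_n|t|)^{-2/q}.
\]
By Duhamel's formula and \eqref{unit},
\[
\big|\la e^{i\tau_n\cL}u_n(\tau_n)-u_n(0),e_n\ra_\cE\big|\le C(L,A,\varphi)\,|\tau|^{-1/q}.
\]
Letting $n\to\infty$ and then $\tau\to-\infty$ proves \eqref{vis}.

\textbf{Step 3: different classes are orthogonal.} For inequivalent parameters, consider
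\[
\la e_n,e_n'\ra_\cE=\la e^{i(t_n-t_n')\cL}\varphi_n,\cL\varphi_n'\ra .
\]
We have $\|\varphi_n\|_2\lesssim N_n^{-1}$ and $\|\cL\varphi_n'\|_2\lesssim N_n'$. By symmetry, the pairing tends to zero unless $N_n\sim N_n'$.

If $N_n\sim N_n'$, the dispersive estimate from $L^1_xL^2_y$ to $L^\infty_xL^2_y$ bounds it by $(N_n^2|t_n-t_n'|)^{-d/2}$. In the remaining case $N_n^2|t_n-t_n'|$ is bounded and $N_n\dist(z_n,z_n')\to\infty$. Take a cutoff $\chi$ equal to $0$ near $z_n$ and to $1$ near $z_n'$, with $|\nabla\chi|\lesssim\dist(z_n,z_n')^{-1}$. The local mass inequality from the proof of Lemma \ref{conc} bounds the pairing by $N_n|t_n-t_n'|/\dist(z_n,z_n')$, which tends to zero.

By \eqref{vis} and Bessel's inequality there are at most $C(A)$ classes. With Step 1, at most $C(A)$ intervals are of type (I). This completes the proof of Theorem \ref{main}.\qed

\section{Appendix}
\subsection{Further remarks}
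\begin{remark}
On $\R^m\times\T^n$ with $n=1,2$, scattering is expected for $4/m\le p\le4/(m+n-2)$ \cite{HP}. Theorem \ref{main} contains both endpoints in every dimension. For $n=2$ and for the lower endpoint with $n=1$, take $Y=\T^2$. For the upper endpoint with $n=1$, take $Y=\R\times\T$. The interior of the range is \cite{TV2}.
\end{remark}

\begin{remark}
The product structure cannot be replaced by a condition on volume growth, as a known construction of gap solitons shows. Give $\R\times\T^2$ the metric $dx^2+a(x)^2dy^2$, where $a>0$ is smooth, periodic and non-constant. This metric may be arbitrarily close to the flat one. The function $e^{-iEt}\varphi(x)/a(x)$, with $\varphi$ real, solves the defocusing quintic equation exactly when
\[
-\varphi''+(a''/a-E)\varphi=-a^{-4}\varphi^5 .
\]
Since $a''/a$ is not constant, Borg's theorem shows that $-\partial_x^2+a''/a$ has a finite spectral gap. For $E$ in such a gap the equation has a nonzero solution in $H^1(\R)$ \cite{Pan}. This standing wave does not scatter.
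\end{remark}

\begin{remark}
The constants in Theorems \ref{main} and \ref{abs} come from compactness and are not explicit. The argument does not treat powers below $4/d$. Nor does it treat cross-sections of dimension three or more, for which $p=4/d$ is energy-supercritical.
\end{remark}

\end{document}
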